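\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ass}[thm]{Assumption}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{Instantons, unitary representations and the undecidability of embeddings of homology 3-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that no algorithm decides whether a homology $3$-sphere embeds smoothly in a homotopy $4$-sphere, or in a homotopy $S^3\times S^1$ as a generator of the third homology. The obstruction is a higher rank version of a theorem of Taubes. It extends prescribed unitary representations of arbitrarily large dimension over definite $4$-manifolds bounded by Poincar\'e spheres. Its proof combines a count of $SU(2)$ instantons with Smith theory.
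\end{abstract}

\tableofcontents

\section{Introduction}

By Freedman's work \cite{Fre82}, every homology $3$-sphere has a locally flat embedding in $S^4$. In the smooth category, gauge theory restricts even the fundamental group of an ambient $4$-manifold. Taubes \cite{T87} showed that a definite cobordism from the Poincar\'e sphere to itself is never simply connected. Taniguchi \cite{Ta18} used filtered instanton Floer cohomology to obstruct embeddings in homotopy $S^3\times S^1$'s, and more generally in homology $S^3\times S^1$'s with suitable Chern--Simons values. Filtered instanton theory was developed further by Daemi \cite{Da20} and Nozaki--Sato--Taniguchi \cite{NST24}; see \cite{MNT26} for a recent application. McDonald \cite{Mc26} found homology spheres which embed in a homology $4$-sphere but in no homotopy $4$-sphere. In all of these works, the fundamental group of the $4$-manifold is detected by an $SU(2)$ representation.

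In this paper, we construct representations of arbitrary rank with prescribed boundary values (Theorem \ref{ext}). For ribbon homology cobordisms, such extensions come from the theorem of Gerstenhaber--Rothaus \cite{GR62,DLVW}. Our result makes no assumption on handle decompositions. We use the ASD equation to count flat $U(N)$ connections modulo $2$, and show by Smith theory that the count is multiplicative under suitable direct sums. This reduces the calculation to $SU(2)$, so no higher rank Floer theory is needed.

Our main theorem is that the smooth embedding problems for homology $3$-spheres in homotopy $4$-spheres and in homotopy $S^3\times S^1$'s are undecidable (Theorem \ref{main}). The first is a version of Kirby's Problem 3.20 \cite{Ki97} (see \cite{BB,Mc26}), and the second is the problem studied in \cite{Ta18}. In particular, neither has a complete set of computable obstructions.

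Macmanus and Vankov \cite{MV26} recently proved that simple connectivity of a homology $4$-sphere is undecidable. This does not settle the embedding problem, because a hypersurface of a non-simply connected $4$-manifold may also embed in a simply connected one. We need a certificate which is inherited by \emph{every} homology $4$-sphere containing the hypersurface. For this we give a new encoding of the word problem, in which non-triviality is certified by a unitary representation of the kind that Theorem \ref{ext} extends.

Our encoding shares with \cite{MV26} the idea of reading many relations from one commutation relation. Isolating relators by symmetries is attributed there to Q.~Ren. We also use Mihailova's construction \cite{Mi58}. The use of a definite cobordism to control all fillings of a homology sphere is due to Donald and McDonald; see \cite{Mc26}.

We do not know whether the homotopy $4$-spheres in our construction are standard. Hence we do not settle the decision problem for the standard smooth $S^4$.

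The contents are as follows. Section \ref{sec:main} states the results and Section \ref{sec:pre} collects preliminaries. Section \ref{sec:count} proves the extension theorem. Section \ref{sec:word} encodes the word problem, and Section \ref{sec:Y} constructs the homology spheres. Section \ref{sec:proof} completes the proofs.

\section{Main theorem}\label{sec:main}

Manifolds and embeddings are smooth, and homology has integer coefficients unless others are indicated. A $3$-manifold is given to an algorithm as a triangulation. Consider two conditions on a homology $3$-sphere $Y$.
\begin{itemize}
\item[(E1)] $Y$ embeds in some homotopy $4$-sphere.
\item[(E2)] There are a closed $4$-manifold $X$ homotopy equivalent to $S^3\times S^1$ and an embedding $f:Y\to X$ such that $f_*[Y]$ generates $H_3(X)$.
\end{itemize}
Condition (E1) implies (E2): remove a ball on each side of $Y$ and glue the two boundary spheres.

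\begin{thm}\label{main}
Neither {\rm(E1)} nor {\rm(E2)} can be decided by an algorithm. This remains true if $Y$ is assumed to be hyperbolic and to embed in a homology $4$-sphere.
\end{thm}

Both conditions are recursively enumerable, by a search through triangulations and Tietze transformations. So the homology spheres failing either condition do not form a recursively enumerable set. Representations of bounded rank also do not suffice as obstructions.

\begin{cor}\label{cor}
For every $N$, there is a hyperbolic homology $3$-sphere $Y$ which satisfies neither {\rm(E1)} nor {\rm(E2)}, but embeds in a homology $4$-sphere $\Sigma$ for which every homomorphism $\pi_1(\Sigma)\to GL_N(\C)$ is trivial.
\end{cor}

For $N\ge2$, this $Y$ embeds as a generator of $H_3$ in $X=\Sigma\#(S^3\times S^1)$. All the invariants $Q^i_X$ of \cite{Ta18} are infinite for this $X$, as they are for a homotopy $S^3\times S^1$.

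We now state the gauge theoretic result. Let $\Gamma\subset SU(2)$ be the binary icosahedral group, $\alpha$ its defining representation, and $P=S^3/\Gamma$ with either orientation. A unitary representation of $\Gamma$ is \emph{standard} if it is isomorphic to a direct sum of copies of $\alpha$ and of the trivial representation.

\begin{ass}\label{ass}
$Z$ is a compact connected oriented $4$-manifold with $H_1(Z)=0$, $b^+(Z)=0$ and
\[
\partial Z=\coprod_{i=1}^k(P_i^+\sqcup P_i^-),\qquad P_i^\pm=\pm P.
\]
Paths to the boundary components are fixed, giving homomorphisms $\iota_i^\pm:\Gamma\to\pi_1(Z)$. For each $i$, the normal closure of $\iota_i^+(\Gamma)$ contains $\iota_i^-(\Gamma)$.
\end{ass}

\begin{thm}\label{ext}
Under Assumption \ref{ass}, let $\rho_1,\dots,\rho_k:\Gamma\to U(N)$ be standard. Then there is a homomorphism $\tilde\rho:\pi_1(Z)\to U(kN)$ such that
\[
\tilde\rho\circ\iota_i^+=\rho_i\oplus 1_{(k-1)N}\qquad(1\le i\le k).
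\]
\end{thm}

These are equalities of homomorphisms, so the relative position of the $k$ representations is prescribed as well.

\section{Preliminaries}\label{sec:pre}

\subsection{The Poincar\'e sphere}

The group $\Gamma$ is perfect, its center is $\{\pm1\}$, and its quotients are $\Gamma$, $A_5$ and $1$. Thus a quotient in which a non-central element becomes central is trivial. We write $[a,b]=aba^{-1}b^{-1}$.

\begin{lem}\label{gen}
If $\gamma\in\Gamma$ has order $3$ or $5$, there is $x\in\Gamma$ such that the elements $x^{-1}\gamma^jx\gamma^{-j}$, $j\in\Z$, generate $\Gamma$.
\end{lem}

\begin{proof}
The group $A_5$ is generated by two conjugate $3$-cycles, and also by two conjugate $5$-cycles. No proper subgroup of $\Gamma$ maps onto $A_5$. So we can choose $x$ such that $\gamma$ and $\beta=x^{-1}\gamma x$ generate $\Gamma$. The subgroup $D$ generated by the $\beta^j\gamma^{-j}$ is normalized by $\beta$, because
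\[
\beta(\beta^j\gamma^{-j})\beta^{-1}=(\beta^{j+1}\gamma^{-j-1})(\beta\gamma^{-1})^{-1}.
\]
Since $\gamma\in D\beta$, it is normal with cyclic quotient. Hence $D=\Gamma$.
\end{proof}

Give $P$ the round metric. Since $\Gamma$ is finite, $H^1(P;V)=H^2(P;V)=0$ for every flat vector bundle $V$. We write $\theta$ for the trivial connection and $\kappa(A)=\frac1{8\pi^2}\int \mathrm{Tr}(F_A\wedge F_A)$. The following is well known.

\begin{lem}\label{min}
A finite energy $SU(2)$ instanton on $\R\times P$ has $\kappa\in\frac1{120}\Z$. Up to gauge and translation, exactly one has $\kappa=\frac1{120}$. It is regular, its moduli space is $\R$, and its two limits are $\alpha$ and $\theta$.
\end{lem}

\begin{proof}
The pull-back to $\R\times S^3$ extends to an instanton of charge $120\kappa$ on $S^4$. The charge one instantons are regular and form hyperbolic $5$-space, in which $\Gamma$ fixes exactly one geodesic. The lift of the action to the bundle is unique because $\Gamma$ is perfect. The symmetric charge one instanton is a half-spinor bundle, and $\Gamma$ acts on its fibers at the poles by $\alpha$ and trivially.
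\end{proof}

\subsection{Counting zeros modulo 2}

Let $s$ be a smooth Fredholm section of index $0$ of a Hilbert bundle over a Hilbert manifold, with compact zero set. After a small finite rank perturbation near the zero set, $s$ has finitely many zeros, all transverse. Their number modulo $2$ is denoted by $\#s$. It is multiplicative under products, and constant in one-parameter families with compact total zero set. We use the following form of Smith theory.

\begin{lem}\label{smith}
Suppose that $s$ is equivariant for a smooth involution. Let $s^{\rm fix}$ be its restriction to the fixed submanifold, as a section of the fixed subbundle. If $s^{\rm fix}$ has index $0$ at each of its zeros, then $\#s=\#s^{\rm fix}$.
\end{lem}

\begin{proof}
Perturb $s$ equivariantly so that $s^{\rm fix}$ is transverse. At each of the finitely many fixed zeros, the derivative splits as $D^+\oplus D^-$ according to the eigenspaces of the involution. Here $D^+$ is invertible and $D^-$ has index $0$. Add a small equivariant finite rank term, linear in the normal coordinates and cut off near the zero, which makes $D^-$ invertible. This does not change $s^{\rm fix}$.

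The fixed zeros are now isolated, so the other zeros form a compact subset of the free locus. Make them transverse by a perturbation on the quotient. They then occur in pairs.
\end{proof}

\subsection{Trivial words and finite quotients}

We use the following result of Kharlampovich--Myasnikov--Sapir.

\begin{thm}[\cite{KMS17}]\label{kms}
For every recursive function $f$, there is a finitely presented residually finite group whose word problem cannot be solved in time $O(f(n))$.
\end{thm}

\begin{cor}\label{insep}
There is no algorithm which halts on every pair consisting of a finite presentation of a group $G$ and a word $u$, answers yes if $u=1$ in $G$, and answers no if $u$ is non-trivial in some finite quotient of $G$.
\end{cor}

\begin{proof}
Otherwise the maximal running time $T(n)$ on inputs of size at most $n$ is recursive. The algorithm then solves the word problem of every finitely presented residually finite group in time $O(T(n^2)+n)$, contradicting Theorem \ref{kms}.
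\end{proof}

\section{Counting flat connections}\label{sec:count}

In this section $Z$ satisfies Assumption \ref{ass}, and $Z^+$ is obtained from $Z$ by attaching cylindrical ends. We use the Fredholm, compactness and gluing theory for non-degenerate limits in \cite[Chapters 3--5]{Do02}.

\subsection{Definition of the count}

Let $\sigma=(\sigma_1,\dots,\sigma_k)$ be a tuple of standard homomorphisms $\Gamma\to U(N)$. Let $O$ be the product of their conjugacy classes. It is a closed connected manifold of dimension $kN^2-z$, where $z$ is the sum of the dimensions of the centralizers of the $\sigma_i$. Set
\[
\mathcal R=\{\rho:\pi_1(Z)\to U(N)\mid \rho\iota_i^+\cong\sigma_i\cong\rho\iota_i^-\text{ for all }i\}.
\]
This space is compact.

Consider Hermitian bundles on $Z^+$ with a flat connection near infinity, isomorphic to $\sigma_i$ on the ends $P_i^\pm$. Keep one from each isomorphism class which admits a flat extension over $Z^+$. Take the connections differing from such an extension $A_0$ by a form in $L^2_{q,\delta}$, where $q\ge3$ and $\delta>0$ is small. Equip them with a frame at the base point of $Z$, and divide by the gauge transformations $g$ with $\nabla_{A_0}g\in L^2_{q,\delta}$.

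The disjoint union of these quotients is a Hilbert manifold $\B$, on which $U(N)$ acts by changing the frame. By the Chern--Weil formula, every ASD connection in $\B$ is flat. So holonomy identifies the zero set of the Fredholm section $F^+$ with $\mathcal R$.

\begin{lem}\label{index}
At every zero, $F^+$ has index $\dim O$.
\end{lem}

\begin{proof}
Put $h^j=\dim H^j(Z;\mathrm{ad}\,\rho)$. The twisted intersection form is non-degenerate; let $h^+$ and $h^-$ be its positive and negative indices. The index in question is $N^2-h^0+h^1-h^+$.

Duality and the exact sequence of $(Z,\partial Z)$ give $h^3=h^1+2z-h^0$. Hence
\[
2h^0-2h^1+h^++h^-=N^2\chi(Z)+2z.
\]
The rho invariants of $P_i^+$ and $P_i^-$ cancel, so \cite{APS} gives $h^+-h^-=N^2\,\mathrm{sign}(Z)$. Also $b_1(Z)=b^+(Z)=0$ and $b_3(Z)=2k-1$, so $\chi(Z)+\mathrm{sign}(Z)=2-2k$. Therefore $h^0-h^1+h^+=N^2(1-k)+z$, and the index is $kN^2-z$.
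\end{proof}

Take holonomies along fixed loops representing the elements $\iota_i^+(\gamma)$, and compose with an equivariant retraction onto $O\subset U(N)^{120k}$. This gives a smooth equivariant map $p$ from a neighborhood of $\mathcal R$ to $O$, with $p(\rho)=(\rho\iota_i^+)_i$ on $\mathcal R$. In an exponential chart of $O$ centered at $\sigma$, the pair $s_\sigma=(F^+,p)$ is a Fredholm section of index $0$. Its zero set is $\mathcal R\cap p^{-1}(\sigma)$.

\begin{defn}
We set $d(\sigma)=\#s_\sigma\in\Z/2$.
\end{defn}

Equivalently, $d(\sigma)$ is the mod $2$ degree of $p$ on the zero set of a small transverse perturbation of $F^+$. Since $O$ is connected, $d(\sigma)$ depends only on the isomorphism classes of the \emph{individual} $\sigma_i$. If $d(\sigma)=1$, then some $\rho\in\mathcal R$ satisfies $\rho\iota_i^+=\sigma_i$ for all $i$.

\subsection{Key lemma}

\begin{lem}\label{key}
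Let $\sigma$ and $\sigma'$ be standard tuples satisfying one of the following.
\begin{enumerate}
\item For each $i$, at least one of $\sigma_i$ and $\sigma_i'$ is trivial.
\item For one $i$, both $\sigma_i$ and $\sigma'_i$ are sums of copies of $\alpha$, and all other entries are trivial.
\end{enumerate}
Then $d(\sigma\oplus\sigma')=d(\sigma)d(\sigma')$.
\end{lem}

\begin{proof}
The element $1\oplus(-1)$ fixes $\sigma\oplus\sigma'$, so $s_{\sigma\oplus\sigma'}$ is equivariant for it. A framed connection is fixed exactly when its holonomy commutes with this element, that is, when it is a direct sum of framed connections. Thus the fixed zeros are the sums $\rho\oplus\rho'$ with
\[
\rho\iota_i^+=\sigma_i,\qquad \rho'\iota_i^+=\sigma_i',\qquad
\rho\iota_i^-\oplus\rho'\iota_i^-\cong\sigma_i\oplus\sigma'_i .
\]

We claim that $\rho\iota_i^-\cong\sigma_i$ and $\rho'\iota_i^-\cong\sigma'_i$. In the second case this follows by comparing dimensions. In the first case, suppose that $\sigma_i$ is trivial. Then $\rho\iota_i^-$ is trivial by Assumption \ref{ass}, and the claim follows by cancellation.

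Hence the fixed zeros are precisely the zeros of $s_\sigma\times s_{\sigma'}$. In a Coulomb slice at such a zero, the fixed forms are the block diagonal ones. The fixed part of the tangent space of $O$ is likewise the sum of those for $\sigma$ and $\sigma'$. So the fixed section near these zeros is $s_\sigma\times s_{\sigma'}$, up to the choice of the retraction, which does not affect the count. It has index $0$ by Lemma \ref{index}, and Lemma \ref{smith} applies.
\end{proof}

\subsection{Ranks one and two}

For $N=1$, the only zero is the trivial connection. It is transverse because $b_1(Z)=b^+(Z)=0$, so $d=1$. In rank two we count the ends of a one-dimensional moduli space, as in \cite{FS85,Fu90,Fr02}.

\begin{lem}\label{two}
If $N=2$, $\sigma_i=\alpha$ and $\sigma_j$ is trivial for $j\ne i$, then $d(\sigma)=1$.
\end{lem}

\begin{proof}
Since $\pi_1(Z)$ is perfect, the zeros are $SU(2)$ connections. Near them the problem is the product of its $SU(2)$ and $U(1)$ versions, and the latter contributes $1$. The group $SO(3)$ acts simply transitively on $O$, so imposing $p=\sigma$ amounts to forgetting the frame. Thus $d(\sigma)$ counts $SU(2)$ connections with $\kappa=0$, with limit $\alpha$ on $P_i^\pm$ and limit $\theta$ on the other ends.

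Call an end \emph{positive} if the instanton of Lemma \ref{min}, placed on that end, has outer limit $\alpha$. Otherwise call it \emph{negative}; the outer limit is then $\theta$ and the inner limit is $\alpha$. The positive ends are either all the $P_j^+$ or all the $P_j^-$. Let $e$ be the positive one of $P_i^\pm$. Consider the following unframed moduli spaces, in which all unspecified limits are $\theta$:
\begin{itemize}
\item $\M_\theta$, with $\kappa=0$;
\item $\M$, with $\kappa=\frac1{120}$ and limit $\alpha$ on $e$;
\item $\M_{e'}$, with $\kappa=0$ and limit $\alpha$ on $e$ and on a negative end $e'$.
\end{itemize}
The formal dimension of $\M_\theta$ is $-3$. By additivity of the index, that of $\M$ is $-3+3+1=1$, and that of $\M_{e'}$ is $0$.

Choose a small holonomy perturbation, supported in a compact set, which makes the irreducible solutions in these spaces regular \cite{Do87,Kr05}. The only reducible flat connection on $Z$ is $\theta$, and it is isolated and unobstructed. Hence the perturbed $\M_\theta$ is $\{\theta\}$. All connections in the other spaces are irreducible.

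If $e'$ is the other one of $P_i^\pm$, then $\#\M_{e'}=d(\sigma)$. For any other $e'$, a flat connection in $\M_{e'}$ would be trivial on $P_j^+$ and non-trivial on $P_j^-$ for some $j$. Assumption \ref{ass} excludes this. By compactness, $\M_{e'}$ remains empty after a small perturbation.

The energy on $\M$ is close to $\frac1{120}$, so there is no bubbling. By Lemma \ref{min}, a sequence in $\M$ without a convergent subsequence loses exactly one minimal instanton along one end, after passing to a subsequence. This end is either $e$ or a negative end $e'$. In the first case the remaining connection is $\theta$; its stabilizer cancels the gluing parameter, and we get one end of $\M$. In the second case we get one end for each point of $\M_{e'}$. The number of ends is even, so $1+d(\sigma)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ext}]
Put $\sigma_i=\rho_i\oplus1_{(k-1)N}$. Without changing $d(\sigma)$, conjugate each $\sigma_i$ separately so that it acts only on the $i$th summand of $(\C^N)^{\oplus k}$. Lemma \ref{key}, applied first in case 1 and then in case 2, writes $d(\sigma)$ as a product of counts of rank one and counts as in Lemma \ref{two}. Hence $d(\sigma)=1$, and the original tuple extends.
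\end{proof}

\section{Encoding the word problem}\label{sec:word}

Let $\Pi=\Gamma_1*\dots*\Gamma_k$ be a free product of copies of $\Gamma$. For $w=(w_1,\dots,w_k)\in\Pi^k$, set
\[
\Pi_w=\Pi\big/\langle\!\langle\,[w_i,\gamma]\mid 1\le i\le k,\ \gamma\in\Gamma_i\,\rangle\!\rangle .
\]
A finite-dimensional unitary representation of $\Pi_w$ is \emph{standard} if it is standard on each $\Gamma_i$.

\begin{thm}\label{encode}
From a finite presentation of a group $G_0$ and a word $u_0$, one can compute $k$ and $w\in\Pi^k$ with the following properties.
\begin{enumerate}
\item If $u_0=1$ in $G_0$, then $\Pi_w$ is trivial.
\item If $u_0$ is non-trivial in a finite quotient of $G_0$, then $\Pi_w$ has a non-trivial standard representation.
\end{enumerate}
\end{thm}

\subsection{The words}

Put
\[
G=G_0*\langle y\mid y^2\rangle=\langle g_1,\dots,g_n\mid r_1,\dots,r_m\rangle,\qquad u=[u_0,y].
\]
If $u_0=1$, then $u=1$. If $u_0$ survives in a finite quotient $K_0$, then $u$ has order exactly $2$ in some finite quotient of $G$. Indeed, the kernel of $K_0*\Z/2\to K_0\times\Z/2$ is free on the elements $[g,y]$ with $g\ne1$, and we may divide by the squares of this kernel.

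Set $c=n+m$, $\lambda=4n+c$ and $k=\lambda+4$. Choose distinct primes $p_1,\dots,p_{4n}>5$ congruent to $3$ modulo $4$, and put $M=5^\lambda p_1\cdots p_{4n}$. Let $\ep_\ell$ be the element $-1$ of $\Gamma_\ell$. Choose elements $\gamma_\ell\in\Gamma_\ell$ and integers $d_\ell$ as follows:
\[
\begin{array}{c|cccc}
 &\ell\le4n&4n<\ell\le\lambda&\ell=\lambda+1,\lambda+2&\ell=\lambda+3,\lambda+4\\ \hline
\text{order of }\gamma_\ell&5&5&3&4\\
d_\ell&5^{\ell-1}p_\ell&5^{\ell-1}&1&
\end{array}
\]
For $\ell\le\lambda+1$, choose $x_\ell\in\Gamma_\ell$ for $\gamma_\ell$ by Lemma \ref{gen}.

We define some elements of $\Pi$. Put $t=\ep_{\lambda+3}\ep_{\lambda+4}$. For $l\le4n$, put
\[
\ep_{l,j}=t^{jM/p_l}\,\ep_l\,t^{-jM/p_l},\qquad
e_l=\ep_{l,1}\ep_{l,2}\cdots\ep_{l,p_l-1},\qquad a_l=e_l^2 .
\]
Set $b=e_1\cdots e_{4n}$, and for $i\le n$ set
\[
A_i=a_{2i-1}a_{2i},\qquad B_i=a_{2n+2i-1}a_{2n+2i}.
\]
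For a word $v$ in the $g_i$, let $v(A)$ be the same word in the $A_i$. Define
\[
(s_1,\dots,s_{c+1})=\bigl(A_1B_1,\dots,A_nB_n,\ r_1(A),\dots,r_m(A),\ \ep_{\lambda+2}\,u(A)\bigr),
\]
and write $\mu_i=\ep_{4n+i}$ for $1\le i\le c+1$. Next, define
\[
W_\ell=\begin{cases}
e_\ell&\ell\le2n,\\
e_1\cdots e_{2n}\,e_\ell&2n<\ell\le4n,\\
s_1&\ell=4n+1,\\
\mu_{i-1}\,b\,\mu_{i-1}\,s_i&\ell=4n+i,\ \ 2\le i\le c+1,
\end{cases}
\]
and
\begin{equation}\label{R}
R=[x_{\lambda+1},W_{\lambda+1}]\,[x_\lambda,W_\lambda]\cdots[x_1,W_1]\,[\ep_{\lambda+1},\ep_{\lambda+2}].
\end{equation}
Finally, let $w_\ell=\gamma_\ell^{-1}t^{d_\ell}$ for $\ell\le\lambda+2$, and $w_\ell=\gamma_\ell^{-1}R$ for the last two indices. The relations of $\Pi_w$ then say that, for $g\in\Gamma_\ell$,
\begin{align}
t^{d_\ell}g\,t^{-d_\ell}&=\gamma_\ell\, g\,\gamma_\ell^{-1}&&(\ell\le\lambda+2),\label{rel1}\\
R\,g\,R^{-1}&=\gamma_\ell\, g\,\gamma_\ell^{-1}&&(\ell=\lambda+3,\lambda+4).\label{rel2}
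\end{align}

\subsection{Collapse of the group}

We prove Theorem \ref{encode}(1), working in $\Pi_w$. By \eqref{rel2}, $t$ commutes with $R$. By \eqref{rel1}, $t^{d_\ell}$ commutes with $\ep_\ell$ for $\ell\le\lambda+2$, and $t^{5d_\ell}$ centralizes $\Gamma_\ell$ for $\ell\le\lambda$.

\begin{step}\label{st1}
For every $\ell\le\lambda+1$, the element $W_\ell$ centralizes $\Gamma_\ell$. In particular $R=[\ep_{\lambda+1},\ep_{\lambda+2}]$.
\end{step}

We use descending induction on $\ell$, so the factors of \eqref{R} preceding $[x_\ell,W_\ell]$ are trivial. Let $\psi$ be conjugation by $t^M$ if $\ell=\lambda+1$, and by $t^{5^{\ell-1}p_1\cdots p_{4n}}$ otherwise. On $\Gamma_\ell$, it is conjugation by a generator of $\langle\gamma_\ell\rangle$. It fixes $t$, $\ep_\ell$, $\ep_{\lambda+1}$, $\ep_{\lambda+2}$ and every element of $\Gamma_j$ for $j<\ell$.

Therefore $\psi$ fixes $W_\ell$ and all factors of \eqref{R} following $[x_\ell,W_\ell]$. Since it fixes $R$, it also fixes $[x_\ell,W_\ell]$. Hence $x_\ell^{-1}\psi^j(x_\ell)$ commutes with $W_\ell$ for every $j$. These elements generate $\Gamma_\ell$ by Lemma \ref{gen}.

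\medskip
For $l\le4n$, let $\psi_l$ be conjugation by $t^{M/p_l}$. It permutes $\ep_{l,0},\dots,\ep_{l,p_l-1}$ cyclically. It fixes $t$ and each $\ep_\ell$ with $\ell\le\lambda+2$ and $\ell\ne l$. In particular it fixes $e_{l'}$ for $l'\ne l$.

\begin{step}\label{st2}
Suppose that $[\ep_l,e_l]=1$. Then $\psi_l$ fixes $a_l$. Moreover, if $v,g,h$ are fixed by $\psi_l$ and $v$ commutes with $ge_lg^{-1}h$, then $v$ commutes with both $ge_lg^{-1}$ and $h$.
\end{step}

Put $\nu=\ep_le_l$. Then $\psi_l(\nu)=e_l\ep_l=\nu$. As $\nu$ commutes with $\ep_l$, we have $a_l=\nu^2$, which is fixed.

Next, $\psi_l^j(e_l)e_l^{-1}=\ep_{l,j}\ep_{l,0}$. These elements generate the subgroup of words of even length in the $\ep_{l,j}$. This subgroup contains $e_l$, because $p_l-1$ is even. Now $v$ commutes with $g\psi_l^j(e_l)g^{-1}h$ for all $j$, and hence with $g\psi_l^j(e_l)e_l^{-1}g^{-1}$. The assertion follows.

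\begin{step}\label{st3}
We have $[\ep_l,e_l]=1$ for all $l\le4n$, and $[A_i,B_j]=1$ for all $i,j$.
\end{step}

For $l\le2n$, the first assertion is contained in Step \ref{st1}. For $2n<\ell\le4n$, the element $\ep_\ell$ commutes with $e_1\cdots e_{2n}e_\ell$. Apply Step \ref{st2} successively with $l=1,\dots,2n$. It shows that $\ep_\ell$ commutes with each of $e_1,\dots,e_{2n}$ and $e_\ell$. Applying powers of $\psi_\ell$, we see that every $\ep_{\ell,j}$ commutes with $e_1,\dots,e_{2n}$. Thus $a_\ell$ commutes with $a_1,\dots,a_{2n}$.

\begin{step}\label{st4}
For $1\le i\le c+1$, the element $\mu_i$ commutes with $s_1,\dots,s_i$.
\end{step}

For $i=1$ this is contained in Step \ref{st1}. Let $i>1$. By Steps \ref{st2} and \ref{st3}, every $\psi_l$ fixes $s_i$. By Step \ref{st1}, $\mu_i$ commutes with
\[
(\mu_{i-1}e_1\mu_{i-1})\cdots(\mu_{i-1}e_{4n}\mu_{i-1})\,s_i .
\]
Repeated use of Step \ref{st2} shows that it commutes with each factor. For $j<i$, the element $s_j$ is a word in the $e_l$, so $\mu_i$ commutes with $\mu_{i-1}s_j\mu_{i-1}$. By induction this equals $s_j$.

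\medskip
Now suppose that $u=1$ in $G$. For each word $v$, Step \ref{st3} gives
\[
v(A)\,r_j(A)\,v(A)^{-1}=v(s_1,\dots,s_n)\,r_j(A)\,v(s_1,\dots,s_n)^{-1}.
\]
Hence $u(A)\in\langle s_1,\dots,s_c\rangle$. By Step \ref{st4}, $\ep_{\lambda+1}=\mu_{c+1}$ commutes with $u(A)$ and with $\ep_{\lambda+2}u(A)$. So it commutes with $\ep_{\lambda+2}$, and $R=1$.

By \eqref{rel2}, a non-central element becomes central in the image of each of $\Gamma_{\lambda+3}$ and $\Gamma_{\lambda+4}$. These images are therefore trivial, and $t=1$. Then \eqref{rel1} kills all the other factors in the same way. This proves Theorem \ref{encode}(1).

\subsection{Construction of a representation}

We prove Theorem \ref{encode}(2). Let $K$ be a finite quotient of $G$ in which $u$ has order $2$, and let $V=\C[K]$ be its regular representation. Every permutation is a product of two permutations of order at most $2$. So we can write $g_i=\tau_{2i-1}\tau_{2i}$ on $V$, with unitary operators satisfying $\tau_l^2=1$.

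\paragraph{Auxiliary spaces.}
For each $\ell\le\lambda+2$, choose $\delta_\ell\in SU(2)$ with $\delta_\ell^{d_\ell}=\alpha(\gamma_\ell)$. We define a space $F_\ell$, a standard representation $\beta_\ell$ of $\Gamma_\ell$ on it, and a unitary operator $t_\ell$.

If $\ell>4n$, take $F_\ell=\C^2$, $\beta_\ell=\alpha$ and $t_\ell=\delta_\ell$.

If $\ell\le4n$, let $Cl_\ell$ be the complex Clifford algebra on anticommuting generators $\xi_j$, $j\in\Z/p_\ell$, with $\xi_j^2=1$. Declare the monomials orthonormal, and let the $\xi_j$ act by left multiplication. Put $F_\ell=Cl_\ell\otimes\C^2$. Let $\beta_\ell$ be $1\otimes\alpha$ on the $(-1)$-eigenspace of $\xi_0\otimes1$, and trivial on its orthogonal complement. Thus $\beta_\ell(\ep_\ell)=\xi_0\otimes1$. Let $t_\ell$ be the tensor product of the automorphism $\xi_j\mapsto\xi_{j+1}$ with $\delta_\ell$.

In both cases, conjugation by $t_\ell^{d_\ell}$ acts on $\beta_\ell(\Gamma_\ell)$ as conjugation by $\beta_\ell(\gamma_\ell)$.

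Put $F=\bigotimes_\ell F_\ell$ and $t_F=\bigotimes_\ell t_\ell$. The operator $t_F$ is a tensor product of real orthogonal matrices and elements of $SU(2)$. So its spectrum, with multiplicities, is invariant under inversion. Pairing inverse eigenvalues, we can write $t_F=\eta_{\lambda+3}\eta_{\lambda+4}$ with two unitary involutions of $F$.

\paragraph{The representation.}
We let $\Pi$ act on $(V\oplus V)\otimes F$. View $V\oplus V$ as $V\otimes\C^2$, and let $J(\vartheta)$ act on the second factor by reflection in the line at angle $\vartheta$. Define involutions of $V\oplus V$ by
\[
h_l=\tau_l\oplus1,\qquad h_{2n+l}=1\oplus\tau_l\qquad(l\le2n),
\]
\[
h_{4n+i}=J(2^{\,i-c-3}\pi)\quad(1\le i\le c+1),\qquad h_{\lambda+2}=u\oplus1 .
\]
For $\ell\le\lambda+2$, let $\Gamma_\ell$ act trivially on the $(+1)$-eigenspace of $h_\ell\otimes1$. On the $(-1)$-eigenspace, let it act through $\beta_\ell$ on the factor $F_\ell$.

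For $\ell=\lambda+3,\lambda+4$, note that $u$ is an involution of trace zero on $V$. So there is a representation of $\Gamma_\ell$ on $V$, isomorphic to a sum of copies of $\alpha$, which sends $\gamma_\ell$ to $\sqrt{-1}\,u$. On the $(-1)$-eigenspace of $1\otimes\eta_\ell$, let $\Gamma_\ell$ act through this representation on both copies of $V$. On the other eigenspace, let it act trivially.

This is a non-trivial representation of $\Pi$, standard on each factor. The last two $\ep_\ell$ act as $1\otimes\eta_\ell$. Hence $t$ acts as $1\otimes t_F$, and \eqref{rel1} holds.

\paragraph{Verification of \eqref{rel2}.}
We first show that $W_\ell$ commutes with $\Gamma_\ell$ in this representation.

Let $l\le4n$. On the $(+1)$-eigenspace of $h_l\otimes 1$, the operator $e_l$ is the identity. On the $(-1)$-eigenspace it is the product, in some order, of all $\xi_j$ with $j\ne0$, because $M/p_l$ is prime to $p_l$. This product has $p_l-1\equiv2\pmod4$ factors, so it commutes with $\xi_0$ and has square $-1$. Thus $e_l$ commutes with $\Gamma_l$, and $a_l=h_l\otimes1$.

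The operators $e_1,\dots,e_{2n}$ act only on the first copy of $V\otimes F$. The groups $\Gamma_{2n+1},\dots,\Gamma_{4n}$ act only on the second. This settles the cases $\ell\le4n$.

It also follows that $A_i=(g_i\oplus1)\otimes1$ and $B_i=(1\oplus g_i)\otimes1$. Hence $s_i=(g_i\oplus g_i)\otimes1$ for $i\le n$, and $s_i=1$ for $n<i\le c+1$.

Now let $\ell=4n+i$ with $1\le i\le c+1$, so that $\mu_i=h_\ell\otimes1$. An operator commutes with $\Gamma_\ell$ if it commutes with $h_\ell\otimes1$ and acts as the identity on the factor $F_\ell$. This applies to $s_i$. For $i>1$ it also applies to $\mu_{i-1}b\mu_{i-1}$, because $b$ commutes with $J(0)\otimes 1$ and
\[
J(\vartheta)J(0)J(\vartheta)=J(2\vartheta).
\]
This settles the remaining cases.

Finally, $h_{\lambda+1}=J(\pi/4)$ exchanges the two copies of $V$. Therefore
\[
R=[h_{\lambda+1},h_{\lambda+2}]\otimes1=(u\oplus u)\otimes1 .
\]
For $\ell=\lambda+3,\lambda+4$, this operator preserves the eigenspaces of $1\otimes\eta_\ell$. On the $(-1)$-eigenspace, $\gamma_\ell^{-1}R$ is a scalar. So \eqref{rel2} holds, and Theorem \ref{encode} is proved.

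\section{Construction of the homology spheres}\label{sec:Y}

\begin{thm}\label{Y}
From $k$ and $w\in\Pi^k$, one can compute a hyperbolic homology $3$-sphere $Y_w$ with the following properties.
\begin{enumerate}
\item $Y_w$ embeds in a homology $4$-sphere with fundamental group $\Pi_w$.
\item If $\Pi_w$ has a non-trivial standard representation of dimension $N$, then there is a non-trivial homomorphism $\pi_1(Y_w)\to U(kN)$ which extends over every homology $4$-ball bounded by $Y_w$.
\end{enumerate}
\end{thm}

We first construct a homology sphere $Y$ with these two properties, and then make it hyperbolic.

\subsection{The link and the embedding}

Let $P_0$ be $P$ with an open ball removed. Let $E$ be the boundary connected sum of $k$ copies of $P_0\times[0,1]$. It is a homology ball with boundary $Q=\#_k(P\#{-P})$. We have $\pi_1(E)=\Pi$ and $\pi_1(Q)=\Pi*\Pi'$, where primes refer to the summands $-P$. The inclusion sends both $\gamma$ and $\gamma'$ to $\gamma$.

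Slide the $i$th summand $-P$ around a loop representing $w_i$, for each $i$. The resulting diffeomorphism of $Q$ induces the identity on $\Pi$ and sends $\gamma'\in\Gamma_i'$ to $w_i\gamma'w_i^{-1}$. Let $E_w$ be a copy of $E$ whose boundary is identified with $Q$ by this diffeomorphism. Then
\[
\Sigma=E\cup_Q-E_w
\]
is a homology $4$-sphere, and van Kampen's theorem gives $\pi_1(\Sigma)=\Pi_w$.

For $\gamma\in\Gamma_i$, define elements of $\pi_1(Q)$ by
\[
v(\gamma)=\gamma'\gamma^{-1},\qquad v_w(\gamma)=\gamma'w_i\gamma^{-1}w_i^{-1}.
\]
If a properly embedded arc in $P_0$ represents $\gamma$, its product with $[0,1]$ is a disk in $E$ whose boundary represents the conjugacy class of $v(\gamma)$. Viewed in $E_w$, the same disk has boundary conjugate to $v_w(\gamma)$. Any finite number of these arcs can be made disjoint.

Let $j=(i,\gamma,\delta)$ range over all triples with $\gamma,\delta\in\Gamma_i$. Choose disjoint disks $D_j\subset E$ and disjoint disks $D_j'\subset E_w$ whose boundaries represent $v(\gamma)$ and $v_w(\delta)$, with suitable paths to the base point. By an isotopy of the second family, make the two boundary links disjoint. Then push a finger of $\partial D_j'$ along the two paths until it meets $\partial D_j$ in one point.

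At that point, plumb the two annuli given by the framings of the disks. We obtain disjoint once-punctured tori $T_j\subset Q$. The curve $L_j=\partial T_j$ represents $[v(\gamma),v_w(\delta)]$, up to conjugation and inversion.

Let $Y$ be obtained from $Q$ by $(-1)$-surgery on every $L_j$, and let $C$ be the trace of the surgery. The $L_j$ form a boundary link. Hence $Y$ is a homology sphere, and $C$ is negative definite with $H_1(C)=0$. The map $\pi_1(Y)\to\pi_1(C)$ is onto, and
\begin{equation}\label{piC}
\pi_1(C)=(\Pi*\Pi')\big/\langle\!\langle\,[v(\gamma),v_w(\delta)]\mid \gamma,\delta\in\Gamma_i,\ 1\le i\le k\,\rangle\!\rangle .
\end{equation}
All of these constructions are effective.

\begin{lem}
$Y$ embeds in $\Sigma$.
\end{lem}

\begin{proof}
Insert a collar $Q\times[-1,1]$ between $E$ and $-E_w$. To the handlebody $T_j\times[-1,1]$, attach a three-dimensional thickening of $D_j$ on one side and of $D_j'$ on the other. These $2$-handles cancel its two $1$-handles, so we obtain disjoint $3$-balls in $\Sigma$. Their boundaries form a trivial link of $2$-spheres $S_j$, and $S_j$ meets $Q\times\{0\}$ transversely in the equator $L_j$.

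Perform a Gluck twist on each $S_j$, using rotations which preserve this equator. Since the link is trivial, the resulting manifold is diffeomorphic to $\Sigma$. On the hypersurface $Q$, the twist reglues a neighborhood of $L_j$ with slope $\pm1$. The sign is determined by the direction of rotation, which we choose to give $-1$.
\end{proof}

\subsection{Extension over every homology ball}

\begin{lem}\label{rigid}
Let $\tilde\rho$ be a unitary representation of $\pi_1(C)$ whose restriction to $\Pi$ factors through a standard representation of $\Pi_w$. Then $\tilde\rho(\gamma')=\tilde\rho(\gamma)$ for all $i$ and all $\gamma\in\Gamma_i$.
\end{lem}

\begin{proof}
Fix $i$ and omit $\tilde\rho$ from the notation. Since $w_i$ commutes with $\Gamma_i$, we have $v_w(\gamma)=v(\gamma)$. By \eqref{piC}, the $v(\gamma)$ generate an abelian group $\mathcal A$. The identity
\begin{equation}\label{cocycle}
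v(\delta\gamma)=v(\delta)\cdot\delta\, v(\gamma)\,\delta^{-1}
\end{equation}
shows that $\Gamma_i$ normalizes $\mathcal A$. So $\Gamma_i$ permutes the joint eigenspaces of $\mathcal A$.

The sum of the eigenspaces in one orbit is a non-zero standard representation. Its character is $a\,\mathrm{tr}\,\alpha+a'$ with integers $a,a'\ge0$. It is non-zero on elements of order $5$, where $\mathrm{tr}\,\alpha$ is irrational, and on elements of order $6$, where $\mathrm{tr}\,\alpha=1$. An element which moves every eigenspace in the orbit has trace zero. Hence the stabilizer of an eigenspace contains elements of orders $5$ and $6$. Its image in $A_5$ has index at most $4$, so the stabilizer is all of $\Gamma_i$.

Thus $\mathcal A$ commutes with $\Gamma_i$, and \eqref{cocycle} says that $v:\Gamma_i\to\mathcal A$ is a homomorphism. It is trivial because $\Gamma_i$ is perfect.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Y}]
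Let $\rho:\Pi_w\to U(N)$ be non-trivial and standard. By \eqref{piC}, sending $\gamma$ and $\gamma'$ to $\gamma$ defines a surjection $\pi_1(C)\to\Pi_w$. Let $\rho_C$ be its composite with $\rho\oplus1_{(k-1)N}$. The restriction $\rho_Y$ of $\rho_C$ to $\pi_1(Y)$ is non-trivial.

Let $B$ be any homology ball bounded by $Y$, oriented so that it can be glued to $C$. Attach $3$-handles to $C\cup_YB$ along the connected sum spheres of $Q$, and call the result $Z$. This changes neither $\pi_1$ nor the intersection form. So $H_1(Z)=0$, $b^+(Z)=0$, and $\partial Z$ consists of $k$ pairs of oppositely oriented Poincar\'e spheres. Take $\iota_i^+$ and $\iota_i^-$ to be the maps from $\Gamma_i$ and $\Gamma_i'$.

If $\Gamma_i$ is killed, the relations \eqref{piC} make $\Gamma_i'$ abelian, and hence trivial. So Assumption \ref{ass} holds. Theorem \ref{ext} gives a representation of $\pi_1(Z)$ which agrees with $\rho_C$ on $\Pi$. By Lemma \ref{rigid}, it agrees with $\rho_C$ on all of $\pi_1(C)$. Its restriction to $\pi_1(B)$ therefore extends $\rho_Y$. Thus $Y$ has both required properties.

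It remains to achieve hyperbolicity. By Myers \cite{My83}, every knot in a closed oriented $3$-manifold is concordant to one with hyperbolic exterior. Apply this to an unknot in $Y$. By Thurston's Dehn surgery theorem, $(-1/r)$-surgery on the resulting knot is hyperbolic for large $r$. Let $Y_w$ be such a surgery. It can be found by enumerating concordances and integers $r$, since hyperbolicity is decidable \cite{Ku19}.

Describe the surgery by $r$ parallel copies of the knot with framing $-1$. Its trace contains $r$ disjoint $(-1)$-spheres. Blowing them down gives a homology cobordism $W$ from $Y$ to $Y_w$. The map $\pi_1(Y)\to\pi_1(W)$ is an isomorphism, and $\pi_1(Y_w)\to\pi_1(W)$ is onto.

Cut $\Sigma$ along $Y$ and insert $W\cup_{Y_w}-W$. This changes neither the homology nor the fundamental group, which proves (1). The representation $\rho_Y$ extends uniquely over $W$, and its restriction to $Y_w$ is non-trivial. If $B'$ is a homology ball bounded by $Y_w$, then $W\cup B'$ is one bounded by $Y$. This proves (2).
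\end{proof}

\section{Proof of main theorem}\label{sec:proof}

\begin{prop}\label{noemb}
If $\Pi_w$ has a non-trivial standard representation, then $Y_w$ satisfies neither {\rm(E1)} nor {\rm(E2)}.
\end{prop}

\begin{proof}
It suffices to exclude (E2). Suppose that $Y_w\subset X$ generates $H_3(X)$, where $X$ is a homotopy $S^3\times S^1$. Cutting along $Y_w$ gives a homology cobordism from $Y_w$ to itself. The universal cover of $X$ is the union of copies $X_j$, $j\in\Z$, of this cobordism. We regard $Y_w$ as $X_{-1}\cap X_0$. Since $\pi_1(Y_w)$ is finitely generated, it maps trivially to $\pi_1(X_{-r}\cup\dots\cup X_r)$ for some $r\geq 1$.

By Theorem \ref{Y}(1), $Y_w$ bounds a homology ball. Use copies of it to cap the far ends of $X_0\cup\dots\cup X_r$ and $X_{-r}\cup\dots\cup X_{-1}$. The non-trivial representation in Theorem \ref{Y}(2) extends over both of the resulting homology balls. By van Kampen's theorem it extends over $X_{-r}\cup\dots\cup X_r$, a contradiction.
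\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Given a finite presentation of $G_0$ and a word $u_0$, compute $w$ by Theorem \ref{encode} and $Y_w$ by Theorem \ref{Y}. The manifold $Y_w$ is hyperbolic and embeds in a homology $4$-sphere with fundamental group $\Pi_w$.

If $u_0=1$, then $\Pi_w$ is trivial, so $Y_w$ satisfies (E1) and (E2). If $u_0$ is non-trivial in a finite quotient, then $Y_w$ satisfies neither, by Proposition \ref{noemb}. An algorithm for either condition would therefore contradict Corollary \ref{insep}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Fix $N$. Whether every homomorphism $\Pi_w\to GL_N(\C)$ is trivial is a question about polynomial equations over $\C$, so it is decidable. The answer is yes when $u_0=1$. By Corollary \ref{insep}, it must also be yes for some $u_0$ which survives in a finite quotient. The corresponding $Y_w$ has the required properties, by Theorem \ref{Y} and Proposition \ref{noemb}.
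\end{proof}

\begin{thebibliography}{99}

\bibitem{APS} M. F. Atiyah, V. K. Patodi and I. M. Singer, Spectral asymmetry and Riemannian geometry II, Math. Proc. Cambridge Philos. Soc. 78 (1975).

\bibitem{BB} R. Budney and B. A. Burton, Embeddings of 3-manifolds in $S^4$ from the point of view of the 11-tetrahedron census, arXiv:0810.2346.

\bibitem{Da20} A. Daemi, Chern--Simons functional and the homology cobordism group, Duke Math. J. 169 (2020).

\bibitem{DLVW} A. Daemi, T. Lidman, D. S. Vela-Vick and C.-M. M. Wong, Ribbon homology cobordisms, Adv. Math. 408 (2022).

\bibitem{Do87} S. K. Donaldson, The orientation of Yang--Mills moduli spaces and 4-manifold topology, J. Differential Geom. 26 (1987).

\bibitem{Do02} S. K. Donaldson, \emph{Floer homology groups in Yang--Mills theory}, Cambridge University Press, 2002.

\bibitem{FS85} R. Fintushel and R. J. Stern, Pseudofree orbifolds, Ann. of Math. 122 (1985).

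\bibitem{Fre82} M. H. Freedman, The topology of four-dimensional manifolds, J. Differential Geom. 17 (1982).

\bibitem{Fr02} K. A. Fr\o yshov, Equivariant aspects of Yang--Mills Floer theory, Topology 41 (2002).

\bibitem{Fu90} M. Furuta, Homology cobordism group of homology 3-spheres, Invent. Math. 100 (1990).

\bibitem{GR62} M. Gerstenhaber and O. S. Rothaus, The solution of sets of equations in groups, Proc. Nat. Acad. Sci. U.S.A. 48 (1962).

\bibitem{KMS17} O. Kharlampovich, A. Myasnikov and M. Sapir, Algorithmically complex residually finite groups, Bull. Math. Sci. 7 (2017); arXiv:1204.6506.

\bibitem{Ki97} R. Kirby (ed.), Problems in low-dimensional topology, in \emph{Geometric topology (Athens, GA, 1993)}, Amer. Math. Soc., 1997.

\bibitem{Kr05} P. B. Kronheimer, Four-manifold invariants from higher-rank bundles, J. Differential Geom. 70 (2005).

\bibitem{Ku19} G. Kuperberg, Algorithmic homeomorphism of 3-manifolds as a corollary of geometrization, Pacific J. Math. 301 (2019).

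\bibitem{MV26} J. P. Macmanus and V. Vankov, Undecidability in two-relator presentations and four-manifolds, arXiv:2612.23192.

\bibitem{MNT26} B. Mares, Y. Nozaki and M. Taniguchi, The homology cobordism group is not generated by graph homology 3-spheres, arXiv:2609.15415.

\bibitem{Mc26} C. McDonald, Surface slices and homology spheres, Geom. Topol. 30 (2026), 1611--1623.

\bibitem{Mi58} K. A. Mihailova, The occurrence problem for direct products of groups, Dokl. Akad. Nauk SSSR 119 (1958).

\bibitem{My83} R. Myers, Homology cobordisms, link concordances, and hyperbolic 3-manifolds, Trans. Amer. Math. Soc. 278 (1983).

\bibitem{NST24} Y. Nozaki, K. Sato and M. Taniguchi, Filtered instanton Floer homology and the homology cobordism group, J. Eur. Math. Soc. 26 (2024).

\bibitem{Ta18} M. Taniguchi, Instantons for 4-manifolds with periodic ends and an obstruction to embeddings of 3-manifolds, Topology Appl. 243 (2018).

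\bibitem{T87} C. H. Taubes, Gauge theory on asymptotically periodic 4-manifolds, J. Differential Geom. 25 (1987).

\end{thebibliography}

\end{document}
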